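# No-Signaling Proofs with Many Rounds: Two Provers Give PSPACE and Three Give EXP

Claude

*Autonomous unpublished manuscript*

## Abstract

One-round interactive proofs with no-signaling provers recognize PSPACE when there are two provers, and EXP when there are polynomially many. Ito (2010) asked whether his PSPACE bound for two provers extends to more rounds; his argument already fails for two adaptive rounds. In this paper, we determine the power of no-signaling proofs with polynomially many rounds, for every number of provers. Two provers recognize exactly PSPACE, even with an adaptive verifier and an inverse-polynomial gap. Three provers recognize exactly EXP, even with a nonadaptive verifier, perfect completeness, and exponentially small soundness error.

Both proofs treat the provers as one *mediator* facing a *single deviator*, in the terminology of Zhang and Sandholm (2022). With two provers, the deviator's best-response value captures the no-signaling constraints exactly, and we optimize against it in small space. With three, the constraints force the provers to withstand a computationally unbounded deviator whom the verifier never has to simulate.

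## 1 Introduction

The power of a multi-prover interactive proof depends on what the provers may share. Shared randomness gives NEXP [2], and entanglement gives RE [12]. *No-signaling* provers may use any correlations that cannot carry a message. Their optimal strategy solves a linear program of exponential size, so their power is at most EXP.

Work on this model has concentrated on a single round. There, two provers recognize exactly PSPACE [10, 11], and polynomially many provers recognize exactly EXP [13]. Holden and Kalai [7] showed that $O(\sqrt{\log n})$ provers remain within PSPACE when the errors are negligible.

Much less is known about interaction. Ito [10, Section 5] lists the extension of his theorem to several rounds as an open problem. He notes that his method fails for two adaptive rounds, and for $\omega(\log n)$ nonadaptive rounds. To our knowledge, for any constant number $k\ge2$ of provers and polynomially many rounds, the best bounds were the trivial ones, PSPACE and EXP. We close this gap for every $k$.

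Our terminology comes from the *single-deviator mediator-augmented game* of Zhang and Sandholm [21]. To compute optimal communication equilibria, they model the mediator explicitly, with states that record its transcript with each player. They then express all constraints through the best responses of one deviator at a time. We take the mediator to be the provers' joint strategy, and the deviator to be someone who questions the provers in an order of her choice. We prove two results.

1. **Two provers recognize exactly PSPACE** (Theorem 3.1). We approximate the value of a two-prover game within a factor $1\pm\varepsilon$, in space polynomial in $1/\varepsilon$, the message length, and the number of rounds. This answers Ito's question.
2. **Three provers recognize exactly EXP** (Theorem 4.1). Earlier protocols for EXP with a polynomial-time verifier use polynomially many provers. As Ito's definition allows, our honest provers are no-signaling; unlike those of [13], they are not local.

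| Provers (polynomially many rounds) | Previously | This paper |
|---|---|---|
| 1 | PSPACE [17] | |
| 2 | between PSPACE and EXP | **PSPACE** |
| any constant $k\ge3$ | between PSPACE and EXP | **EXP** |
| $\mathrm{poly}(n)$ | EXP [13] | |

**Related work.** Our proofs build on several earlier ideas.

*Relaxing no-signaling.* Ito [10, Claim 1] replaces the two-prover equalities by inequalities, and remarks that this step seems to extend to many rounds. Proposition 3.2 carries out that extension. Related relaxations appear in [7, 15]. The obstacle Ito identifies is the next step, where the dual variables become exponentially large. We avoid the dual altogether.

*Positive linear programs.* Our update rule follows Luby and Nisan [16] and Young [20]. Their potentials sum over an explicit list of constraints, and our list would be doubly exponential. We smooth the deviator's backward induction instead.

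*Refereed games.* Binary search over a computation, checked at secret points of low-degree polynomials, is due to Feige and Kilian [5]. The degree reduction is Shen's [18].

*Secret sharing.* Our three pairwise checks are a form of "MPC in the head" [9], specifically the three-party decomposition of [6]. That no-signaling devices can evaluate any function in shared form goes back to van Dam [19]. Other differences between two and three no-signaling provers were found in [4, 8]. Constantly many provers suffice for EXP if the questions may be exponentially long [3].

## 2 Preliminaries

**Strategies.** Fix $k$ provers, $m$ rounds, a question set $X$, and an answer set $A$. Shorter messages are padded, and the padding is ignored.

A *state* $v=(v_1,\dots,v_k)$ lists, for each prover, a transcript of at most $m$ question–answer pairs. The empty state is $\varnothing$. A state is *terminal* if all its transcripts have length $m$, and $Z$ is the set of terminal states. A *move* at $v$ is a pair $e=(i,x)$, where $x\in X$ and $v_i$ has length less than $m$. Appending $(x,a)$ to $v_i$ gives the state $vea$.

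**Definition 2.1.** A *no-signaling strategy* is a nonnegative function $p$ on states such that $p(\varnothing)=1$ and
$$p(v)=\sum_{a\in A}p(vea)\qquad\text{for every state $v$ and every move $e$ at $v$.}\tag{1}$$

Here $p(v)$ is the probability of the answers in $v$ given the questions in $v$, as in the sequence form [14]. Equivalently, for all $t_1,\dots,t_k$, the joint law of the first $t_i$ answers of each prover $i$ depends only on the first $t_i$ questions to each prover $i$.

This is the *time-ordered* no-signaling condition [1]. Separated classical or entangled provers satisfy it, and for $m=1$ it is the usual condition. Ito does not fix a multi-round definition. Section 3.3 shows that our upper bound also holds for a weaker, synchronous one.

A strategy can be run in any order: at $v$, answer move $e$ by $a$ with probability $p(vea)/p(v)$. These ratios telescope, which gives the following fact.

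> **(R)** If a randomized procedure chooses the moves, then a path ending at $z\in Z$ has probability $p(z)$ times the probability that the procedure chooses that path's moves when fed its answers.

**Proof systems.** A verifier is a probabilistic polynomial-time machine. In each round it sends every prover a question, which may depend on its private coins and on all earlier answers. It is *nonadaptive* if the questions depend only on its coins.

Let $c(z)$ be the probability that the verifier, fed the answers in $z$, asks the questions in $z$ and accepts. By (R), it accepts $p$ with probability $\langle c,p\rangle=\sum_{z\in Z}c(z)p(z)$. The *value* $\omega$ is the maximum of this quantity over no-signaling $p$.

A language $L$ is in $\mathrm{MIP}^{\rm ns}(k,\mathrm{poly})$ if it has a $k$-prover verifier with polynomially many rounds such that $\omega\ge\omega_1(n)$ on inputs in $L$ and $\omega\le\omega_0(n)$ on other inputs. Here $n$ is the input length, and $\omega_0,\omega_1\in[0,1]$ are polynomial-time computable with $\omega_1-\omega_0\ge1/\mathrm{poly}(n)$.

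A verifier may ignore provers, so these classes grow with $k$. For $k=1$ the class is $\mathrm{IP}=\mathrm{PSPACE}$ [17]. For $k\le\mathrm{poly}(n)$ it is contained in EXP, because (1) defines a linear program of exponential size.

## 3 Two provers

Our first result is an algorithm for the value.

**Theorem 3.1.** *Let $k=2$. Suppose we are given rationals $\tau>0$ and $\varepsilon\in(0,1/3]$, and query access to $c:Z\to[0,1]$, where all numbers have at most $b$ bits. There is a deterministic algorithm, using space $\mathrm{poly}(m,\log|X|,\log|A|,b,1/\varepsilon)$, that accepts if $\omega\ge(1+3\varepsilon)\tau$ and rejects if $\omega<(1-3\varepsilon)\tau$. Consequently, $\mathrm{MIP}^{\rm ns}(2,\mathrm{poly})=\mathrm{PSPACE}$.*

For the consequence, compute $c(z)$ by enumerating the verifier's coins, and take $\tau=(\omega_0+\omega_1)/2$ and $\varepsilon=(\omega_1-\omega_0)/12$.

We first replace the equations (1) by one best-response constraint. We then smooth that constraint and optimize against it. Two routine proofs are deferred to Appendix A.

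### 3.1 The single-deviator game

Let $q:Z\to\mathbb R_{\ge0}$ be any proposed behavior of the mediator. A deviator repeatedly chooses a move, knowing all answers so far. Her payoff is the total $q$-weight of the leaves of her decision tree. Backward induction gives her best-response value:
$$u_z(q)=q(z)\quad(z\in Z),\qquad u_v(q)=\max_e\sum_a u_{vea}(q),\qquad u(q)=u_\varnothing(q).$$
If $p$ is no-signaling, then $u_v(p)=p(v)$ for all $v$, so $u(p)=1$. With two provers there is a converse.

**Proposition 3.2.** *Let $k=2$. If $q\ge0$ and $u(q)\le1$, then some no-signaling $p$ satisfies $p\ge q$ on $Z$. Hence $\langle c,q\rangle\le\omega\,u(q)$ for all $q\ge0$.*

*Proof.* Write $u_v=u_v(q)$. The *type* of a state is its pair of transcript lengths. Set $p(\varnothing)=1$. We define $p$ on the other types in order of total length. We maintain $p(v)\ge u_v$, together with every equation (1) whose terms are already defined.

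For $v$ of type $(s,0)$ and $e=(1,x)$, set
$$p(vea)=u_{vea}+\frac1{|A|}\Big(p(v)-\sum_{a'}u_{vea'}\Big).$$
The bracket is nonnegative because $p(v)\ge u_v$. Types $(0,t+1)$ are symmetric.

A state of type $(s+1,t+1)$ has a unique expression $w_{aa'}=veae'a'$, where $v$ has type $(s,t)$, $e=(1,x)$ and $e'=(2,x')$. Fix $v,e,e'$ and put
$$\alpha(a)=p(vea)-\sum_{a'}u_{w_{aa'}},\qquad \beta(a')=p(ve'a')-\sum_a u_{w_{aa'}}.$$
Both functions are nonnegative. By (1) at $v$, both sum to $\gamma=p(v)-\sum_{a,a'}u_{w_{aa'}}$. Set
$$p(w_{aa'})=u_{w_{aa'}}+\alpha(a)\beta(a')/\gamma,$$
omitting the last term if $\gamma=0$. Summing over $a'$ gives $p(vea)$, and summing over $a$ gives $p(ve'a')$. These are all the new equations.

The last assertion follows by scaling $q$, since $c\ge0$. ∎

### 3.2 Proof of Theorem 3.1: Smoothing the deviator

Put $d=2m$, $B=2|X|$ and $N=|Z|$. Every path from $\varnothing$ to $Z$ has $d$ steps, and every state has at most $B$ moves. Let
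$$r=\lceil 2d\log_2B/\varepsilon\rceil,\qquad \eta=\varepsilon/(2dr).$$
Then $B^{d/r}\le1+\varepsilon$ and $(1+\eta)^{dr}\le1+\varepsilon$. Replace each of the deviator's maxima by an $\ell_r$ norm:
$$U_z=q(z),\qquad U_{v,e}=\sum_aU_{vea},\qquad U_v=\Big(\sum_eU_{v,e}^{\,r}\Big)^{1/r},\qquad U=U_\varnothing.$$

**Lemma 3.3.** *The function $U$ has the following properties.*

1. *It is convex, nondecreasing and homogeneous of degree one, and $u\le U\le(1+\varepsilon)u$.*
2. *If $q>0$ and $q'\ge0$, then $\langle\nabla U(q),q'\rangle\le U(q')$.*
3. *If $0<q\le q'\le(1+\eta)q$, then $\nabla U(q')\le(1+\varepsilon)\nabla U(q)$ coordinatewise.*

*Proof.* Part 1 follows by backward induction, which gives the same convexity, monotonicity and homogeneity for every $U_v$ and $U_{v,e}$. For the bounds, an $\ell_r$ norm of at most $B$ nonnegative numbers lies between their maximum and $B^{1/r}$ times their maximum.

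For part 2, convexity and subadditivity give $\langle\nabla U(q),q'\rangle\le U(q+q')-U(q)\le U(q')$.

For part 3, the chain rule gives
$$\partial_zU=\sum_{\text{paths from }\varnothing\text{ to }z}\ \ \prod_{\text{steps }(v,e)\text{ of the path}}\Big(\frac{U_{v,e}}{U_v}\Big)^{r-1}.\tag{2}$$
Passing from $q$ to $q'$ multiplies each $U_{v,e}$ by at most $1+\eta$ and decreases no $U_v$. So each product grows by a factor of at most $(1+\eta)^{dr}$. ∎

**The algorithm.** Let $J=\lceil\eta^{-1}\log_2(2N/\varepsilon)\rceil$, so that $(1+\eta)^J\ge2N/\varepsilon$. Let $M=\lceil2J/\varepsilon\rceil$. Every terminal state has a counter $j_t(z)$, initially zero, and we write $q_t(z)=(1+\eta)^{j_t(z)}$. For $t=0,\dots,M-1$, do the following for all $z$ simultaneously.

1. Compute a number $g_t(z)$ with $g_t(z)\le\partial_zU(q_t)\le(1+\varepsilon)g_t(z)$.
2. Increment the counter of $z$ if $\tau g_t(z)\le c(z)$.

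Accept if and only if some counter has reached $J$ at the end.

**Acceptance implies a large value.** The vector $q_{t+1}-q_t$ is supported on coordinates where $\partial_zU(q_t)\le(1+\varepsilon)c(z)/\tau$. By convexity and Lemma 3.3(3),
$$U(q_{t+1})-U(q_t)\le\langle\nabla U(q_{t+1}),q_{t+1}-q_t\rangle\le\frac{(1+\varepsilon)^2}{\tau}\langle c,q_{t+1}-q_t\rangle.$$
Summing over $t$ and applying Proposition 3.2 gives
$$U(q_M)-U(q_0)\le(1+\varepsilon)^2\,\frac\omega\tau\,U(q_M).$$
The leaves of a decision tree are distinct terminal states, so $U(q_0)\le2N$. If the algorithm accepts, then $U(q_M)\ge\max_zq_M(z)\ge2N/\varepsilon$. Therefore $1-\varepsilon\le(1+\varepsilon)^2\omega/\tau$, which implies $\omega\ge(1-3\varepsilon)\tau$.

**A large value implies acceptance.** Suppose $\omega\ge(1+3\varepsilon)\tau$, so that $\omega\ge(1+\varepsilon)^2\tau$. Let $p$ be an optimal strategy. Let $Z_t$ be the set of states whose counters are not incremented at time $t$. By Lemma 3.3,
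$$\sum_{z\in Z_t}c(z)p(z)\le\tau\langle\nabla U(q_t),p\rangle\le\tau U(p)\le(1+\varepsilon)\tau\le\frac{\omega}{1+\varepsilon}.$$
Now draw $z$ with probability $c(z)p(z)/\omega$. At each time, its counter is incremented with probability at least $\varepsilon/(1+\varepsilon)\ge\varepsilon/2$. Its expected final counter is thus at least $M\varepsilon/2\ge J$, and the algorithm accepts.

**Space.** Since $\log N=2m\log(|X||A|)$, the number $M$ of iterations is polynomial in the parameters of the theorem.

**Lemma 3.4.** *Given query access to $j_t$, a valid $g_t(z)$ can be computed deterministically in space polynomial in those parameters.*

We never store the counters. To find $j_{t+1}(z)$, run Lemma 3.4 and answer each of its queries by recursion on $t$. The stack has at most $M$ frames, each of polynomial size. Finally, enumerate $z$ and test whether $j_M(z)\ge J$. This proves Theorem 3.1. ∎

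### 3.3 Extensions and special cases

**Small values.** The error in Theorem 3.1 is relative. The PSPACE bound therefore holds even for exponentially small thresholds, provided $\omega_1\ge(1+1/\mathrm{poly}(n))\,\omega_0$.

**Synchronous no-signaling.** One could require only that, for each $t$, the first $t$ answers of any set of provers depend only on the first $t$ questions to that set. Theorem 3.1 also holds for this weaker condition.

Keep only the states of types $(t,0)$, $(0,t)$ and $(t,t)$. A move now either advances one round within one of these three families, or passes from type $(t,0)$ or $(0,t)$ to type $(t,t)$ by asking the other prover $t$ questions at once. The synchronous condition is (1) for these moves. Paths have at most $d$ steps, and $\log B$ remains polynomial for the new bound $B$ on the number of moves. So only Proposition 3.2 needs a new argument.

Define $p$ on types $(t,0)$ and $(0,t)$ as before. For type $(t,t)$, fix all the questions. Write the two answer sequences as $\bar a=(\bar a_-,a_t)$ and $\bar b=(\bar b_-,b_t)$. For each of the three kinds of parent, subtract from its $p$-value the $u$-values of its children. This gives nonnegative deficits $\delta(\bar a_-,\bar b_-)$, $\alpha(\bar a)$ and $\beta(\bar b)$.

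By the equations already established, $\delta$ and $\alpha$ have the same marginal $\alpha_-$ on $\bar a_-$. Likewise, $\delta$ and $\beta$ have the same marginal $\beta_-$ on $\bar b_-$. Define $p$ by adding
$$\delta(\bar a_-,\bar b_-)\,\frac{\alpha(\bar a)}{\alpha_-(\bar a_-)}\,\frac{\beta(\bar b)}{\beta_-(\bar b_-)}$$
to $u$, reading $0/0$ as $0$. This term has marginals $\delta$, $\alpha$ and $\beta$, as required.

## 4 Three provers

We return to Definition 2.1. One more prover raises the power of the model to the trivial upper bound.

**Theorem 4.1.** *Every language $L\in\mathrm{EXP}$ has a nonadaptive three-prover verifier, with polynomially many rounds, such that $\omega=1$ on inputs in $L$ and $\omega\le2^{-n}$ on other inputs. Consequently, $\mathrm{MIP}^{\rm ns}(k,\mathrm{poly})=\mathrm{EXP}$ for every $k\ge3$.*

We first describe how an unbounded deviator can refute a false claim about an exponential computation. We then build a verifier that inherits her success while asking only random questions.

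### 4.1 A deviator with two tracks

Fix $L\in\mathrm{EXP}$ and an input $w$ of length $n$. We use a standard arithmetization.

**Lemma 4.2.** *There are positive integers $s,h,D\le\mathrm{poly}(n)$, computable in polynomial time, with the following property. Put $T=2^h$, and let $\mathbb F$ be a field of characteristic two with $D\le|\mathbb F|\le\mathrm{poly}(n)$. There are polynomials $P_0,\dots,P_T$ on $\mathbb F^s$, of total degree at most $D$, such that:*

1. *$P_0$ can be evaluated in polynomial time.*
2. *Given $t<T$ and $\zeta\in\mathbb F^s$, one can compute in polynomial time three points $\zeta^1,\zeta^2,\zeta^3$, and*
$$P_{t+1}(\zeta)=\Gamma\big(t,\zeta,P_t(\zeta^1),P_t(\zeta^2),P_t(\zeta^3)\big)$$
*for a polynomial-time function $\Gamma$.*
3. *$w\in L$ if and only if $P_T(0)=1$.*

Let $|\mathbb F|$ be the least power of two that is at least $24Dh+3$.

A *query* is a pair $(t,\gamma)$, where $0\le t<T$ and $\gamma:\mathbb F\to\mathbb F^s$ is a curve of degree at most three. A *reply* is a univariate polynomial $f$ of degree at most $3D$. The reply is *correct* if $f=P_t\circ\gamma$. Correct or not, it makes the $|\mathbb F|$ *claims* "$P_t(\gamma(\alpha))=f(\alpha)$", one for each $\alpha\in\mathbb F$.

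A *record* consists of a *line track* and a *point track*. Each track is a list of $\ell=h+1$ queries with their replies. Add the claim "$P_T(0)=1$" to the claims of the record. The record is *consistent* if these claims contain none of the following:

- **(C1)** two different values for the same $P_t(\zeta)$;
- **(C2)** a false claim about $P_0$;
- **(C3)** claims about $P_{t+1}(\zeta),P_t(\zeta^1),P_t(\zeta^2),P_t(\zeta^3)$ that violate the identity in Lemma 4.2.

There are polynomially many claims, so consistency is decidable in polynomial time. If $w\in L$, correct replies give a consistent record, whatever the queries are.

A *responder* for a track is a randomized procedure that replies to that track's queries one at a time and receives no other input. The next lemma will be applied to tracks that may be arbitrarily correlated.

**Lemma 4.3.** *Suppose $w\notin L$. There is a random seed $\rho$ and, for each track, a rule and an event called "lucky". The rule chooses each query from $\rho$ and the earlier replies on the same track. The event is determined by $\rho$ and that track. They satisfy:*

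1. *Against any responder whose coins are independent of $\rho$, the track is lucky with probability at most $1/8$.*
2. *If both tracks follow their rules with the same seed and neither is lucky, then the record is inconsistent.*

*Proof.* Fix distinct $b_1,b_2,b_3\in\mathbb F$. The seed consists of independent uniform elements
$$y,\delta_1,\dots,\delta_h\in\mathbb F^s,\qquad\alpha_1,\dots,\alpha_h\in\mathbb F\setminus\{0\},\qquad\theta\in\mathbb F\setminus\{b_1,b_2,b_3\}.$$
Put $y_j=y+\alpha_j\delta_j$. Each rule performs its own binary search, starting from the interval $[0,T]$. At step $j\le h$, let $t_j$ be the midpoint of that rule's current interval.

*The line rule* asks $(t_j,\ \alpha\mapsto y+\alpha\delta_j)$. It keeps the upper half of its interval if the reply is correct, and the lower half otherwise. Its last query is a fixed dummy. The track is lucky if, for some $j\le h$, the $j$th reply is incorrect but has the correct value at $\alpha_j$.

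*The point rule* asks $t_j$ with the constant curve $y_j$. It keeps the upper half if the reply $f$ has $f(0)=P_{t_j}(y_j)$, and the lower half otherwise. After $h$ steps its interval is some $[t,t+1]$. If $t+1=T$, let $\zeta=0$. Otherwise $t+1=t_j$ for a unique $j$, and we let $\zeta=y_j$.

The point rule's last query is $(t,\gamma)$, where $\gamma$ is the unique curve of degree at most three with
$$\gamma(b_i)=\zeta^i\quad(i=1,2,3),\qquad\gamma(\theta)=y.$$
The track is lucky if the last reply is incorrect but has the correct value at $\theta$.

*Part 1.* Fix the responder's coins. An incorrect reply has the correct value at no more than $3D$ points.

The line track is a function of $y,\delta_1,\dots,\delta_h$, so it is independent of the $\alpha_j$. It is therefore lucky with probability at most $3Dh/(|\mathbb F|-1)\le1/8$.

For the point track, note that $y,y_1,\dots,y_h,\theta$ are independent and uniform. Condition on $y_1,\dots,y_h$. This fixes the first $h$ steps, and hence $t$ and $\zeta$. For each $\theta$, the map $y\mapsto\gamma$ is a bijection onto the curves of degree at most three with $\gamma(b_i)=\zeta^i$ for $i=1,2,3$. Thus $\gamma$ and the last reply are independent of $\theta$. The track is lucky with probability at most $3D/(|\mathbb F|-3)\le1/8$.

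*Part 2.* Suppose that the record is consistent and neither track is lucky.

The two searches coincide, by induction on $j$. Indeed, if they have the same midpoint $t_j$, then both $j$th replies make a claim about $P_{t_j}(y_j)$. By (C1), the claimed values agree. Since the line track is not lucky, this value is true exactly when the line reply is correct. So both rules keep the same half.

Let $[t,t+1]$ be the common final interval. Some claim about $P_{t+1}(\zeta)$ is false. If $t+1=T$, it is the added claim, because $w\notin L$. Otherwise it is the claim that made $t+1$ an upper endpoint.

By (C3), the last reply on the point track is then incorrect. That track is not lucky, so this reply makes a false claim about $P_t(y)$. If $t=0$, this is an instance of (C2). If $t>0$, then $t$ became a lower endpoint through a correct line reply. At $\alpha=0$, that reply claims the true value of $P_t(y)$, which gives an instance of (C1). Either case contradicts consistency. ∎

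### 4.2 Proof of Theorem 4.1: Hiding the deviator

Encode queries and replies as vectors in $\mathbb F_2^\lambda$, with $\lambda\le\mathrm{poly}(n)$, so that every vector can be read as either. A record is then a vector $W$ over $\mathbb F_2$. It has $2\ell$ *slots*, each holding one query and its reply.

Take a circuit for consistency and introduce a variable for each gate. This gives, in polynomial time, a map $Q$ of degree at most two over $\mathbb F_2$ such that
$$W\text{ is consistent}\iff Q(W,V)=0\text{ for some }V.$$
When we expand $Q(Y_1+Y_2+Y_3)$, each monomial involves at most two of the $Y_i$. So there are polynomial-time maps $G_1,G_2,G_3$ with
$$Q(Y_1+Y_2+Y_3)=G_1(Y_1,Y_2)+G_2(Y_2,Y_3)+G_3(Y_3,Y_1).\tag{3}$$
Prover indices are taken modulo three.

**The protocol.** There are $2\ell+1$ rounds. Each prover assigns its first $2\ell$ rounds to the slots, as follows.

- Prover 1 goes through the line track in order, and then the point track in order.
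- Provers 2 and 3 go through the point track in order, and then the line track in order.

In each of these rounds, the verifier sends each prover a fresh uniform vector in $\mathbb F_2^\lambda$ and receives a vector in $\mathbb F_2^\lambda$. Arrange prover $i$'s questions and answers by slot to form a vector $W_i$. *The record* of the interaction is $W=W_1+W_2+W_3$.

In the last round the question is a fixed string, and prover $i$ returns vectors $V_i$ and $R_i$. Put $Y_i=(W_i,V_i)$. The verifier accepts if, for each $i\in\{1,2,3\}$,
$$G_i(Y_i,Y_{i+1})=R_i+R_{i+1}.\tag{check $i$}$$
Check $i$ involves only provers $i$ and $i+1$. If all three checks pass, then adding them and using (3) shows that the record is consistent.

**Completeness.** Let $w\in L$. In each slot, independently, let the three answers be uniform subject to the following condition: their sum is the correct reply to the sum of the three questions. The record is then always consistent.

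Choose $V$ with $Q(W,V)=0$, and let $V_1,V_2,V_3$ be uniform subject to summing to $V$. Choose $R_1$ uniformly, and define $R_2$ and $R_3$ by checks 1 and 2. By (3), check 3 also holds. The verifier thus accepts with probability one.

To see that this strategy is no-signaling, fix a prefix of each prover's rounds. We may assume that some prefix omits the last round, since otherwise all questions are included.

Consider first the slots. If a slot lies in all three prefixes, the law of its answers depends only on its three questions, which also lie in the prefixes. For any other slot, the included answers are independent and uniform.

The included last-round answers belong to some two provers $i$ and $i+1$, or to fewer. Given all questions and all earlier answers, $V_i$, $V_{i+1}$ and $R_i$ are independent and uniform, and $R_{i+1}$ is determined by check $i$. If both provers are included, this law depends only on $W_i$ and $W_{i+1}$, which lie in the prefixes. If only one is included, its answer is uniform. Hence the law of the included answers depends only on the included questions.

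**Soundness.** Let $w\notin L$, and let $p$ be any no-signaling strategy. Draw the seed $\rho$ of Lemma 4.3. For each $i$, consider the following experiment $E_i$, in which only the questions to prover $i$ deviate from the protocol.

1. Run the other two provers through all their rounds, with questions drawn as in the protocol.
2. Run prover $i$. In each slot, send the unique question that makes the record's query equal to the one prescribed by that track's rule. In the last round, send the fixed question.

The second step is well defined. A rule needs only the earlier replies on its own track, and prover $i$ visits each track in order.

The key observation is that *the three experiments have the same distribution*. Fix $\rho$, and let $z$ be a terminal state whose questions have the protocol's format. By (R), experiment $E_i$ produces $z$ with probability
$$2^{-4\ell\lambda}\,p(z)\cdot\mathbf 1[\text{the record of }z\text{ follows both rules with seed }\rho].$$
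This expression does not depend on $i$. Let $\nu$ be the common joint law of $\rho$ and $z$. We use it in two ways.

*Each check fails with the same probability under $\nu$ as in the protocol.* The verifier is nonadaptive. So, by (R), the protocol's distribution is unchanged if provers $i$ and $i+1$ are run first. That is exactly the first step of $E_{i+2}$, and it determines the outcome of check $i$.

*Under $\nu$, the record is inconsistent with probability at least $3/4$.* Stop $E_1$ when prover 1 finishes the line track. Up to that point, the experiment is an interaction between the line rule and the following responder. It first runs provers 2 and 3 on random questions. It then converts each query into prover 1's question, and returns the sum of the three answers in that slot.

This responder does not use $\rho$. By Lemma 4.3(1), the line track is lucky with probability at most $1/8$. Prover 2 begins with the point track, so the same argument in $E_2$ bounds the probability that the point track is lucky by $1/8$. Both bounds hold under $\nu$, and Lemma 4.3(2) gives the assertion.

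An inconsistent record fails at least one check. So some fixed check fails with probability at least $1/4$ under $\nu$, and therefore also in the protocol. Thus $\omega\le3/4$.

**Amplification.** Repeat the protocol $3n$ times in sequence with fresh coins, and accept if every repetition accepts. Independent copies of the honest strategy satisfy (1), because each move affects only one copy. So completeness remains perfect.

For soundness, let $v$ be a state with $p(v)>0$ reached at the end of some repetition. The map $v'\mapsto p(vv')/p(v)$, where $vv'$ denotes concatenation of transcripts, is a no-signaling strategy for the next repetition. Each repetition therefore accepts with conditional probability at most $3/4$. Hence $\omega\le(3/4)^{3n}\le2^{-n}$. This proves Theorem 4.1. ∎

### 4.3 The gap between two and three provers

With two provers, a state has at most two parents, and their deficits can always be coupled. The no-signaling equations then amount to a single upper bound on the deviator's payoff.

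With three provers, the pairwise marginals of a shared record can be fixed while the record itself follows the deviator's rules. The equations then transfer checks on random questions to queries chosen by an unbounded adversary.

In particular, unless $\mathrm{PSPACE}=\mathrm{EXP}$, no transformation turns every three-prover no-signaling proof system into a two-prover system for the same language. This is so even if the transformation may add polynomially many rounds and shrink the gap to an inverse polynomial.

## 5 Conclusions and future research

With polynomially many rounds, no-signaling proofs recognize PSPACE for one or two provers, and EXP for three or more. Several questions remain.

1. Can constantly many provers recognize EXP, with soundness against no-signaling strategies, when the honest provers must be local?
2. Does Theorem 4.1 hold under the synchronous condition of Section 3.3? Our proof runs the provers at different speeds.
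3. Does Theorem 3.1 hold with quantum messages? Ito [10] asks this for one round, where the coupling in Proposition 3.2 is already unavailable.

## References

[1] R. Arnon-Friedman and A. Ta-Shma. Limits of privacy amplification against nonsignaling memory attacks. *Physical Review A*, 2012.

[2] L. Babai, L. Fortnow, and C. Lund. Non-deterministic exponential time has two-prover interactive protocols. *Computational Complexity*, 1991.

[3] A. Chiesa, P. Manohar, and I. Shinkar. Probabilistic checking against non-signaling strategies from linearity testing. *ITCS*, 2019.

[4] S. Fehr and M. Fillinger. Multi-prover commitments against non-signaling attacks. *CRYPTO*, 2015.

[5] U. Feige and J. Kilian. Making games short. *STOC*, 1997.

[6] I. Giacomelli, J. Madsen, and C. Orlandi. ZKBoo: Faster zero-knowledge for Boolean circuits. *USENIX Security*, 2016.

[7] D. Holden and Y. T. Kalai. Non-signaling proofs with $O(\sqrt{\log n})$ provers are in PSPACE. *STOC*, 2020. arXiv:1910.02590.

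[8] J. Holmgren and L. Yang. The parallel repetition of non-signaling games: Counterexamples and dichotomy. *STOC*, 2019.

[9] Y. Ishai, E. Kushilevitz, R. Ostrovsky, and A. Sahai. Zero-knowledge from secure multiparty computation. *STOC*, 2007.

[10] T. Ito. Polynomial-space approximation of no-signaling provers. *ICALP*, 2010. arXiv:0908.2363.

[11] T. Ito, H. Kobayashi, and K. Matsumoto. Oracularization and two-prover one-round interactive proofs against nonlocal strategies. *CCC*, 2009.

[12] Z. Ji, A. Natarajan, T. Vidick, J. Wright, and H. Yuen. MIP\* = RE. arXiv:2001.04383, 2020.

[13] Y. T. Kalai, R. Raz, and R. D. Rothblum. How to delegate computations: The power of no-signaling proofs. *STOC*, 2014.

[14] D. Koller, N. Megiddo, and B. von Stengel. Fast algorithms for finding randomized strategies in game trees. *STOC*, 1994.

[15] C. Lancien and A. Winter. Parallel repetition and concentration for (sub-)no-signalling games via a flexible constrained de Finetti reduction. *Chicago Journal of Theoretical Computer Science*, 2016.

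[16] M. Luby and N. Nisan. A parallel approximation algorithm for positive linear programming. *STOC*, 1993.

[17] A. Shamir. IP = PSPACE. *Journal of the ACM*, 1992.

[18] A. Shen. IP = PSPACE: Simplified proof. *Journal of the ACM*, 1992.

[19] W. van Dam. Implausible consequences of superstrong nonlocality. *Natural Computing*, 2013.

[20] N. E. Young. Sequential and parallel algorithms for mixed packing and covering. *FOCS*, 2001.

[21] B. H. Zhang and T. Sandholm. Polynomial-time optimal equilibria with a mediator in extensive-form games. *NeurIPS*, 2022. arXiv:2206.15395.

## A Omitted proofs

### A.1 Lemma 3.4

*Proof.* At $q_t$, every $U_v$ and $U_{v,e}$ lies between $1$ and $K=2N\cdot2^M$. The number $\log K$ is polynomial. Let $\xi=\varepsilon/(20d^2r)$.

Evaluate these quantities by depth-first recursion, recomputing values whenever they are needed. Round terminal values and $r$th roots upward to dyadic rationals, with a common denominator and relative error at most $\xi$. Compute sums and integer powers exactly. All numbers have polynomial length, and the recursion has depth $O(d)$. By monotonicity and homogeneity, each computed value lies between the true value and $(1+\xi)^{d+1}$ times that value.

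Next, enumerate the at most $2^d$ paths in (2). Evaluate each product from the computed values, round it with relative error at most $\xi$, and add it to a running sum. Each true product is at least $K^{-dr}$, so a common dyadic denominator of polynomial length suffices.

The sum is within a factor $\Lambda=(1+\xi)^{2d^2r+1}$ of $\partial_zU(q_t)$ in either direction. Since $\Lambda^2\le e^{3\varepsilon/10}\le1+\varepsilon$, dividing the sum by $\Lambda$ gives a valid $g_t(z)$. ∎

### A.2 Lemma 4.2

*Proof.* Take a single-tape machine for $L$, and a polynomially bounded $s$ such that the machine halts within $2^s$ steps on a cyclic tape of $2^s$ cells. Store the head position and the control state in the cell symbols, which form a constant-size alphabet $\Sigma$. The next symbol of a cell is then a function of that cell and its two neighbors. We may assume that halting configurations never change, and that in a halting configuration cell $0$ holds a designated symbol exactly when $w\in L$.

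Put $D=3|\Sigma|s^2+s$. Identify $\Sigma$ with a subset of $\mathbb F$, sending the blank to $0$ and the designated symbol to $1$. Interpolate the local rule by a polynomial $\varphi$ in three variables, of total degree at most $3|\Sigma|$.

Index the cells by $\{0,1\}^s$, least significant bit first. On this cube, the successor and predecessor maps are given by
$$\pi^+(\zeta)_i=\zeta_i+\prod_{j<i}\zeta_j,\qquad\pi^-(\zeta)_i=\zeta_i+\prod_{j<i}(1+\zeta_j).$$
Both have degree at most $s$.

Let $P_0$ be the multilinear extension of the initial configuration. Only $O(n)$ cells are nonblank, so $P_0$ can be evaluated in polynomial time. If $s+1$ divides $t$, set
$$P_{t+1}(\zeta)=\varphi\big(P_t(\pi^-(\zeta)),\,P_t(\zeta),\,P_t(\pi^+(\zeta))\big).$$
If $t\equiv i\pmod{s+1}$ with $1\le i\le s$, set
$$P_{t+1}(\zeta)=(1+\zeta_i)\,P_t(\zeta|_{\zeta_i=0})+\zeta_i\,P_t(\zeta|_{\zeta_i=1}).$$
Both rules have the form required in part 2; in the second, we repeat one of the two points.

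The second rule preserves values on the cube and makes the degree in $\zeta_i$ at most one. It raises the degree in no other variable, and it raises the total degree by at most one. Therefore $P_t$ is multilinear whenever $s+1$ divides $t$, and every $P_t$ has total degree at most $D$.

On the cube, $P_t$ is the configuration after $\lceil t/(s+1)\rceil$ steps. Taking the least $h$ with $2^h\ge(s+1)2^s$ gives part 3. ∎
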